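\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\eps}{\epsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\sgn}{\operatorname{sgn}}

\title{An endpoint square function estimate for the cone in $\RR^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the square function estimate for the cone in $\RR^3$ holds in weak $L^4$ with an absolute constant. As a consequence, the wave envelope estimate holds without loss for $2<p<4$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}

Let $\Gamma=\{\xi_1^2+\xi_2^2=\xi_3^2,\ 1/2\le\xi_3\le1\}$, and let $\{\theta\}$ be the usual boundedly overlapping family of $1\times R^{-1/2}\times R^{-1}$ sectors covering its $R^{-1}$-neighborhood. Throughout, $f=\sum_\theta f_\theta$, where the spectrum (Fourier support) of $f_\theta$ lies in $\theta$, and
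$$Sf=\Big(\sum_\theta|f_\theta|^2\Big)^{1/2}.$$
Guth, Wang and Zhang \cite{GWZ} proved that $\|f\|_4\le C_\eps R^\eps\|Sf\|_4$. Cushman, Demeter and Wu \cite{CDW} replaced $R^\eps$ by $(\log R)^{1/4}$ and showed that this factor is necessary. We prove that the loss disappears in weak $L^4$.

\begin{theorem}\label{main}
There is an absolute constant $C$ such that, for all $R\ge1$ and $\beta>0$,
$$\beta^4\,|\{x\in\RR^3:|f(x)|>\beta\}|\le C\int_{\RR^3}(Sf)^4 .$$
\end{theorem}

This is best possible: $L^{4,\infty}$ cannot be replaced by any Lorentz space $L^{4,q}$ with $q<\infty$.

The main estimate of \cite{GWZ} involves wave envelopes. For each dyadic $s\in[R^{-1/2},1]$, group the $\theta$ into sectors $\tau$ of aperture $s$. For each $\tau$, tile $\RR^3$ by translates $U$ of the $Rs^2\times Rs\times R$ box dual to $\tau$ in shape, and let $S_Uf=(\sum_{\theta\subset\tau}|f_\theta|^2)^{1/2}1_U$. Put
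$$W_p(f)=\sum_s\sum_\tau\sum_U|U|^{1-p/2}\|S_Uf\|_2^p .$$
Theorem 1.3 of \cite{GWZ} states that $\|f\|_4^4\le C_\eps R^\eps W_4(f)$, and Lemma 1.4 there states that
\begin{equation}\label{gwz}
\|Sf\|_4^4\le CW_4(f).
\end{equation}

\begin{cor}\label{env}
We have $\|f\|_{L^{4,\infty}}^4\le CW_4(f)$, and $\|f\|_p^p\le C_pW_p(f)$ for $2<p<4$.
\end{cor}

\begin{cor}\label{large}
For $4<p<\infty$ we have $\|f\|_p\le C_pR^{1/2-2/p}\|Sf\|_p$. For $4<p<8$ this is sharp up to the constant $C_p$.
\end{cor}

With an extra factor $R^\eps$ these bounds were known; see \cite{GWZ,MG,G}. We do not settle whether $\|f\|_p\le C_p\|Sf\|_p$ for $2<p<4$. Our proof uses compactness, so it gives no numerical value for $C$.

\subsection{Proof strategy}

Order the sectors by angle and let $A=2\im\sum_{\theta<\theta'}f_\theta\bar f_{\theta'}$. If the sectors are separated, then $\|A\|_2\le\|Sf\|_4^2$. We show that $A$ detects the places where the amplitude of $f$ grows.

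Fix $\beta$. At each point, widen the aperture until some angular piece of $f$ first exceeds $\beta$. This produces a family of planks of many sizes. We subtract a small multiple of a wave packet on each plank, and keep the lost intensity as a nonnegative density. Following the effect on $A$ gives a Bessel-type inequality that is uniform in the number of scales. It shows that, unless $\|Sf\|_4$ is large, most planks carry bounded energy and are nearly invisible to $A$. A rigidity argument shows that $f$ is close to a plane wave of amplitude at most $\beta$ near such a plank. So $|f|$ rarely reaches $2\beta$ there, and we obtain a good-$\lambda$ inequality in the sense of \cite{BG}.

\subsection{Relationship with earlier work}

The function $A$ and its $L^2$ bound (Lemma \ref{area}) are due to \cite{CDW}. Their superorthogonality relations cannot by themselves give Theorem \ref{main}. Indeed, dividing every $f_\theta$ by $|f|$ and multiplying the measure by $|f|^4$ preserves those relations, and turns the weak norm into the strong one.

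Pruning wave packets at many scales goes back to \cite{GMW}. Du \cite{D} combined pruning with a telescoping argument, which also retains the removed intensity, to prove a lossless weak $L^6$ bound for the parabola. Our selection of planks is in the style of time-frequency analysis \cite{LT}. The frequency decomposition in Step 3 of Section \ref{secenergy} is a variant of the one behind \eqref{gwz}.

\section{Proof of the corollaries from Theorem \ref{main}}

For each $\theta$, tile $\RR^3$ by translates $V$ of the dual box $\theta^*$. Take a nonnegative partition of unity $\{\eta_V\}$ with spectrum in $\theta-\theta$ and with $\eta_V$ decaying rapidly away from $V$. After discarding some tiles, put $f'_\theta=f_\theta\sum_{V\text{ kept}}\eta_V$. Theorem \ref{main} and \eqref{gwz} apply to $f'=\sum f_\theta'$, since the sectors are only dilated by a constant.

\begin{proof}[Proof of Corollary \ref{env}]
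The first claim follows from \eqref{gwz}. For the second, let $d(U,U')$ be one plus the distance, counted in tiles, between two boxes of the same tiling. Put
$$e(U)=\sum_{U'}d(U,U')^{-10}|U'|^{-1}\|S_{U'}f\|_2^2 .$$
Then $e(U')\lesssim d(U,U')^{10}e(U)$ and $\sum|U|e(U)^{p/2}\lesssim W_p(f)$. Discard $V$ if it meets a box $U$, belonging to some $\tau\supset\theta$, with $e(U)>\beta^2$. By orthogonality, $\|f-f'\|_2^2\lesssim\sum_{e(U)>\beta^2}|U|e(U)$. Also
$$|U'|^{-1}\|S_{U'}f'\|_2^2\lesssim\sum_{e(U)\le\beta^2}d(U,U')^{-90}e(U),$$
so $W_4(f')\lesssim\sum_{e(U)\le\beta^2}|U|e(U)^2$. Hence
$$|\{|f|>\beta\}|\lesssim\sum_U|U|\min\big(e(U)\beta^{-2},e(U)^2\beta^{-4}\big).$$
Integrate against $\beta^{p-1}d\beta$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{large}]
Let $h=c\beta R^{-1/2}$, and keep $V$ if $\sup\eta_V^{1/2}|f_\theta|>h$. For small $c$ we have $|f-f'|\le\beta/2$. Local constancy of $|f_\theta|$ gives $h^4\sum_{\rm kept}|V|\lesssim\sum_\theta\int_{|f_\theta|>c'h}|f_\theta|^4$. Therefore
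$$\beta^4|\{|f|>\beta\}|\lesssim\int(Sf')^4\lesssim\int_{Sf>h}(Sf)^4+h^4\sum_{\rm kept}|V|\lesssim\int_{Sf>c'h}(Sf)^4 .$$
Integrate against $\beta^{p-5}d\beta$.

For sharpness take the standard example, in which $\hat f$ is a smooth bump on the $R^{-1}$-neighborhood of $\Gamma$ and $f_\theta(0)\sim1$. Let $1\le r\le R^{1/2}$. By stationary phase, $|f|\gtrsim R^{1/2}/r$ on a set of measure $\gtrsim r^4$, near the dual cone at height $\sim r^2$. On the other hand, $(Sf)^2\gtrsim R^{1/2}/r$ only on a set of measure $\lesssim r^4$, and $\|Sf\|_p^p\sim R^2$ for $4\le p<8$. Since $\|f\|_p\gtrsim R^{1/2}$, sharpness follows. The same example gives $\|f\|_{L^{4,q}}\gtrsim(\log R)^{1/q}\|Sf\|_4$.
\end{proof}

\section{Outline of the proof of the main theorem}

\subsection{Reductions}

We use linear coordinates in which the cone is $\xi_1\xi_3=\xi_2^2$, and write
$$x=(y,z,t),\qquad x(a)=y+az+a^2t,\qquad \xi=(\lambda,\lambda a,\lambda a^2+\mu).$$
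Thus $x\cdot\xi=\lambda x(a)+\mu t$. We call $a$ the \emph{direction} of $\xi$ and $\mu$ its \emph{defect}. Fix $c_0=10^{-4}$ and $K=2^{14}$. An absolute constant $0<\rho<c_0/2$ will be chosen last. \emph{Implicit constants do not depend on $\rho$.}

Cut the cone into $O_\rho(1)$ pieces by smooth multipliers independent of $R$. By Minkowski's inequality these increase $\|Sf\|_4$ by at most a constant. After linear changes of variables and a splitting into boundedly many subfamilies, we may assume the following, with $\delta\sim R^{-1/2}$:
\begin{itemize}
\item the spectrum of $f$ lies in $\{1\le\lambda\le1+\rho,\ |a|\le1,\ |\mu|\le\delta^2\}$;
\item the directions of $f_\theta$ lie within $\delta$ of a point $a_\theta$, and these points are $2K\delta$-separated.
\end{itemize}
By multiplying by a wide band-limited bump, we may also assume that each $f_\theta$ is Schwartz. Put
$$G=(Sf)^2,\qquad X=\int G^2,\qquad Z=\sup_\beta\beta^4|\{|f|>\beta\}|<\infty .$$

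\begin{prop}\label{good}
For a suitable absolute $\rho$, and all $\beta>0$,
$$\beta^4|\{|f|>2\beta\}|\le Z/32+CX .$$
\end{prop}

Taking the supremum gives $Z\le Z/2+16CX$, which proves Theorem \ref{main}. From now on $\beta$ is fixed.

\subsection{Planks}

Let $\chi$ be an even bump, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Let $P_{a,s}$ have symbol $\chi((\xi_1-1)/c_0)\,\chi((\xi_2/\xi_1-a)/s)$. It is a convolution in $(y,z)$ at fixed $t$, uniformly bounded on $L^\infty$.

A \emph{plank} $T$ is a triple $(x_T,a_T,s_T)$. The \emph{coordinates of $T$} assign to the point $x_T+x$ the vector $(x(a_T),s_Tx'(a_T),s_T^2t)$. In these coordinates $\lambda$ is unchanged, the direction becomes $(a-a_T)/s_T$, and the defect becomes $\mu/s_T^2$. Let $|T|=s_T^{-3}$ be the Jacobian and $rT$ the ball of radius $r$ in these coordinates. For $j\ge0$ put
$$P_j=P_{0,2^j},\qquad d_j=1+|(4^{-j}y,2^{-j}z,t)|,\qquad w_j=8^{-j}d_j^{-4}.$$
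We write $P_{T,j},d_{T,j},w_{T,j}$ for these objects taken in the coordinates of $T$, and set
$$\Omega_T=\sum_{j\ge0}2^{-j/10}8^{-j}d_{T,j}^{-7/2},\qquad\text{so that}\quad\int\Omega_T\sim|T| .$$

Let $s_0$ be the least dyadic number that is at least $\delta\rho^{-1/2}$, and let $E_0=\{\sup_a|P_{a,s_0}f|>\beta\}$. Each $P_{a,s_0}f$ involves $O_\rho(1)$ sectors. The contribution of each is at most $|f_\theta|*k_\theta$, where $k_\theta$ has bounded mass and is independent of $a$. Hence
\begin{equation}\label{E0}
\beta^4|E_0|\le C_\rho\sum_\theta\|f_\theta\|_4^4\le C_\rho X .
\end{equation}

Let $E=\{|f|>2\beta\}\setminus E_0$. Since $P_{0,1}f=f$, each $x\in E$ has a least dyadic $s(x)>s_0$ such that $|P_{a(x),s(x)}f(x)|>\beta$ for some $a(x)$. Go through the scales in increasing order. At scale $s$, as long as possible, select a plank $(x,a(x),s)$ with $x\in E$, $s(x)=s$ and $\sum\Omega_{T'}(x)<1/2$, where the sum is over the planks already selected. The process stops because $E$ is bounded. We obtain a finite family, ordered by time of selection $\prec$, with
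\begin{equation}\label{select}
\sum_T\Omega_T\ge\tfrac12\ \text{ on }E,\qquad\sum_{T'\preceq T}\Omega_{T'}(x_T)\lesssim1 .
\end{equation}

Let $v_T$ be $f/\beta$ in the coordinates of $T$. The Schwartz function $v=v_T$ satisfies
\begin{equation}\label{first}
\operatorname{supp}\hat v\subset\{1\le\lambda\le1+\rho,\ |\mu|\le\rho\},\qquad|P_0v(0)|>1\ge\sup_a|P_{a,1/2}v(0)| .
\end{equation}
Let $D_1,D_2$ be the differential operators with symbols $\lambda-1$ and $\lambda\mu=\xi_1\xi_3-\xi_2^2$. We call $v$ (and $T$) \emph{$\Lambda$-regular} if, for all $j\ge0$,
\begin{equation}\label{reg}
\int w_j|P_jv|^2\le\Lambda2^{j/5},\qquad\int w_j\big(|D_1P_jv|^2+|D_2P_jv|^2\big)\le\Lambda8^j\rho .
\end{equation}
Since $P_jv$ is band-limited, this implies $|P_jv|\le C_{j,\Lambda}d_0^2$.

\begin{lemma}\label{count}
We have $\sum_T|T|\le C_1Z\beta^{-4}$ with $C_1$ absolute. The planks that are not $\Lambda$-regular satisfy $\sum|T|\lesssim\Lambda^{-1}Z\beta^{-4}$.
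\end{lemma}

\subsection{Energy and test functionals}

Let $\phi$ be a wave with defect $0$ and $|\lambda-1|\le c_0$, whose spatial Fourier transform at $t=0$ is $\chi(a)$ times a smooth function of $\lambda$ that is constant on $[1,1+c_0/2]$. Normalize it so that
$$\alpha(t)=\int v\bar\phi\,dy\,dz$$
satisfies $\alpha(0)=P_0v(0)$. The spectrum of $\alpha$ lies in $[-\rho,\rho]$. The function $\phi$ decays rapidly in $(|y|+|z|)/(1+|t|)$, so $|\alpha|\le C_\Lambda(1+|t|)^4$ for regular $v$. Fix $\gamma(t)\sim(1+|t|)^{-100}$ and $\omega(y,z)\sim(1+|y|+|z|)^{-40}$, with spectra in the unit ball and $\int\omega=1$. Define
$$I(v)=\int\gamma\,\omega\,|\alpha|^2|v|^2 .$$

For $\zeta\in\RR^3$ put
$$q_\zeta(c)=\zeta_3-2c\zeta_2+c^2\zeta_1,\qquad\Delta(\zeta)=\zeta_2^2-\zeta_1\zeta_3 .$$
A root of $q_\zeta$ is an \emph{upcrossing} if $q_\zeta'>0$ there, and a \emph{downcrossing} if $q_\zeta'<0$. There is at most one of each. We use two countable families of functionals.

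\smallskip
(A) Fix a Schwartz function $g_1(y)>0$ with spectrum in $[-c_0,c_0]$. Fix a Schwartz function $g_2(z,t)$ with integral $1$ and spectrum in the disc of radius $1/10$. For dyadic $M\ge2$ and rational $z_0,t_0$, put $g=e^{iy}g_1(y)g_2(M(z-z_0),M^2(t-t_0))$ and $v^\circ=P_{0,KM}v$. Define
$$\cL(v)=\int|\alpha|^2\,\bar g\,v^\circ(v-v^\circ)\bar v .$$

(B) Let $\hat g_2$ run through a countable dense subset of $C_c^\infty(\{(\zeta_2,\zeta_3):\zeta_2<0\})$. Choose $j$ large. Then choose a Schwartz $g_1(y)$ of integral $1$, with $\hat g_1$ constant near $0$ and of small support. Do this so that, on a neighborhood of the spectrum of $g=g_1g_2$, we have $0<\sqrt\Delta<2^{j-2}$, and $q_\zeta$ has an upcrossing in $|c|\le2^{j-1}$ and no downcrossing in $|c|\le2^{j+2}$. Define
$$\cL(v)=\int|\alpha|^2g\,\big(|v|^2-2|P_jv|^2\big).$$

Enumerate all these functionals as $\cL_1,\cL_2,\dots$.

\begin{lemma}\label{energy}
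With sums over the $\Lambda$-regular planks,
$$\beta^4\sum_T|T|\,I(v_T)\le C_\Lambda(X+Z).$$
For each $k$ there is $\rho_k>0$ such that, if $\rho\le\rho_k$, then
$$\beta^4\sum_T|T|\,|\cL_k(v_T)|\le C_{\Lambda,k}X^{1/2}(X+Z)^{1/2}.$$
\end{lemma}

\begin{lemma}\label{rigid}
Given $\Lambda,C_0,r,\eps>0$, there is $n$ with the following property. Suppose that $\rho\le1/n$ and that the Schwartz function $v$ satisfies \eqref{first} and \eqref{reg}. Suppose also that $I(v)\le C_0$ and $|\cL_k(v)|\le1/n$ for $k\le n$. Then $|\{|x|\le r:|v(x)|>2\}|\le\eps$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{good}, assuming the lemmas]
We choose the constants in order.
\begin{enumerate}
\item Choose $r$ so that $\int_{(rT)^c}\Omega_T\le|T|/(400C_1)$. By \eqref{select}, the part of $E$ outside $\bigcup rT$ has measure at most $Z\beta^{-4}/200$.
\item Choose $\Lambda$ so that the irregular planks have $\sum|rT|\le Z\beta^{-4}/200$.
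\item Choose $C_0$ so that the regular planks with $I(v_T)>C_0$ have $\sum|rT|\le(X+Z)\beta^{-4}/200$.
\item Take $n$ from Lemma \ref{rigid} with $\eps=1/(200C_1)$. Finally choose $\rho\le\min(1/n,\rho_1,\dots,\rho_n)$.
\end{enumerate}
By Lemma \ref{energy}, the regular planks with $|\cL_k(v_T)|>1/n$ for some $k\le n$ have $\sum|rT|\le(Z/200+CX)\beta^{-4}$. Every remaining plank has $|E\cap rT|\le\eps|T|$, so these planks contribute at most $Z\beta^{-4}/200$. Adding these five bounds and \eqref{E0} finishes the proof.
\end{proof}

\section{Differences of frequencies}

All wave frequencies below have $|\lambda-1|\le c_0$. We regard a product $F\bar F'$ as an integral over pairs $(\xi,\xi')$, each contributing the frequency $\xi-\xi'$. The \emph{length} of a pair is $\ell=|a-a'|$. The pair is \emph{positive} if $a<a'$, and \emph{proper} if $\ell>0$ and $|\mu|,|\mu'|\le c_0\ell^2$. We write $[F,F']$ for the part of $F\bar F'$ that comes from positive pairs.

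Since $q_\xi(c)=\lambda(a-c)^2+\mu$, we have
\begin{equation}\label{disc}
\Delta(\xi-\xi')=\lambda\lambda'\ell^2-(\lambda-\lambda')(\mu-\mu').
\end{equation}

\begin{lemma}\label{pairs}
For a proper pair, $|\sqrt\Delta-\ell|\le10^{-3}\ell$, and $q_{\xi-\xi'}$ has a root within $10^{-3}\ell$ of $(a+a')/2$. This root is an upcrossing if the pair is positive and a downcrossing otherwise.

Suppose that $\xi_1-\xi_2=\xi_3-\xi_4$, that all four defects are at most $\sigma^2$ in size, and that $\ell=|a_1-a_2|\ge K\sigma/4$. If $a_2-a_1$ and $a_4-a_3$ have the same sign, then $|a_1-a_3|,|a_2-a_4|\le\ell/100$. Otherwise $|a_1-a_3|\ge100\ell$.
\end{lemma}

\begin{proof}
At distance $u\in[-\ell,\ell]$ from the midpoint, $q_{\xi-\xi'}$ differs from $2(a'-a)u$ by at most $7c_0\ell^2$. Together with \eqref{disc}, this gives the first part. The other root, if there is one, is at distance $2\sqrt\Delta/|\lambda-\lambda'|\ge10^3\ell$. In the second part, \eqref{disc} shows that both pairs are proper and have nearly the same length. Their midpoints are close to the same root or to different roots, according to the signs.
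\end{proof}

Put $\cE_0=\sum_{\theta<\theta'}f_\theta\bar f_{\theta'}$ and $A=2\im\cE_0$, so that $|f|^2=G+2\re\cE_0$. The spectrum of $G$ lies in $|\Delta|\le5\delta^2$, so $G$ is orthogonal to all proper pairs of length at least $K\delta$. We include the short proof of the next lemma.

\begin{lemma}[\cite{CDW}]\label{area}
$\|A\|_2^2\le X$.
\end{lemma}

\begin{proof}
We have $\|A\|_2^2=\sum\sgn(\theta_2-\theta_1)\sgn(\theta_4-\theta_3)\int f_{\theta_1}\bar f_{\theta_2}\bar f_{\theta_3}f_{\theta_4}$. By \eqref{disc}, in a nonzero term $\theta_1=\theta_3$ holds exactly when $\theta_2=\theta_4$. These terms sum to at most $X$.

In the other terms, exchange $\theta_2$ and $\theta_3$. The integral does not change. By Lemma \ref{pairs}, the original sign is positive when $|a_1-a_3|\le|a_1-a_2|/100$ and negative when $|a_1-a_3|\ge100|a_1-a_2|$, and one of these cases occurs. The exchange reverses the two cases, so these terms cancel.
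\end{proof}

\begin{lemma}\label{cubic}
Let $F$ and $\varphi$ have defects at most $M^2$ in size, and let the directions of $\varphi$ lie in $[-M,M]$. Put $F^\circ=P_{0,KM}F$, let $F^\pm$ be the part of $F-F^\circ$ with $\pm a>0$, and put $b=\varphi\overline{F^+}+F^-\bar\varphi$. Then
$$2\re\int\overline{[F,F]}\,b=\re\int\bar\varphi\,\big(F^2-(F^\circ)^2\big)\bar F .$$
\end{lemma}

\begin{proof}
Both sides are real parts of integrals over $\xi_0+\xi_2=\xi_1+\xi_3$, where $\xi_0$ comes from $\bar\varphi$ and $\xi_2$ from $\bar F$. Let $\chi^\circ,\chi^\pm$ be the three cutoffs. The symbol on the right is $1-\chi^\circ(a_1)\chi^\circ(a_3)$. The symmetrized symbol on the left is
$$1_{a_1<a_2}\chi^+(a_3)+1_{a_1>a_2}\chi^-(a_3)+1_{a_3<a_2}\chi^+(a_1)+1_{a_3>a_2}\chi^-(a_1).$$
By symmetry assume $|a_1-a_0|\le a_3-a_0$. If $a_3-a_0<KM/2$, both symbols vanish.

Otherwise apply Lemma \ref{pairs} to $\xi_0-\xi_3=\xi_1-\xi_2$. It gives $a_1<a_2$ and $|a_1-a_0|\le(a_3-a_0)/100$. So the right symbol is $\chi^+(a_3)$, and so is the sum of the first two terms on the left. If $|a_1|\ge KM$, apply the lemma to $\xi_0-\xi_1=\xi_3-\xi_2$. It shows that $a_2-a_3$ and $a_1$ have opposite signs. So the last two terms always vanish.
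\end{proof}

\section{Packing estimates and the proof of Lemma \ref{count}}

The estimates of this section also hold for any subfamily of the selected planks. Fix $j$ and abbreviate $d_T=d_{T,j}$ and $D=8^j2^{j/10}$. Say that $T'$ is \emph{below} $T$ if $T'\preceq T$ and $|a_{T'}-a_T|\lesssim2^js_T$. In that case the norm defining $d_{T'}$ is dominated by the one defining $d_T$, so $d_{T'}(x_T)\lesssim d_{T'}(x)+d_T(x)$. By \eqref{select},
\begin{equation}\label{P1}
\sum_{T'\text{ below }T}d_{T'}(x)^{-7/2}\lesssim D\,d_T(x)^{7/2}.
\end{equation}
Given $a$, $x$ and $r\ge1$, consider the planks with $|a-a_T|\lesssim2^js_T$ and $d_T(x)\le r$. All of them are below the last one, $T''$, and satisfy $d_T(x_{T''})\lesssim r$. By \eqref{select} there are $O(Dr^{7/2})$ of them. Summing over dyadic $r$,
\begin{equation}\label{P2}
\sum_{T:\,|a-a_T|\lesssim2^js_T}w_{T,j}(x)\lesssim2^{j/10}.
\end{equation}
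Suppose that $|g_T|\lesssim8^{-j}d_T^{-8}$, and that $g_T\perp g_{T'}$ unless one plank is below the other. Then \eqref{P1} gives
\begin{equation}\label{orth}
\Big\|\sum_Tg_T\Big\|_2^2\lesssim2^{j/10}\sum_T|T| .
\end{equation}

\begin{lemma}\label{bessel}
For any Hilbert space valued $g$ and any $\tau\ge0$,
$$\sum_T\int w_{T,j}|P_{T,j}g|^2\lesssim2^{j/10}\int_{|g|>\tau}|g|^2+\tau^2\sum_T|T| .$$
\end{lemma}

\begin{proof}
The part of $g$ where $|g|\le\tau$ gives the last term, so assume $\tau=0$. For dyadic $r\ge2$ let $Q_T=\{d_T\le r\}$. It suffices to prove $\sum_T\int_{Q_T}|P_{T,j}g|^2\lesssim Dr^{7/2}\|g\|_2^2$.

Let $k_{TT'}$ be the kernel of $P_{T,j}P_{T',j}$. It vanishes unless one plank is below the other, and it is then a rapidly decaying bump of bounded mass adapted to the earlier plank. By Schur's test we need
$$\sum_{T'}|k_{TT'}|*1_{Q_{T'}}(x)\lesssim Dr^{7/2}\qquad(x\in Q_T).$$
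A plank $T'\preceq T$ contributes $O((r/d_{T'}(x_T))^{7/2})$, and we sum using \eqref{select}. For $T'\succ T$ the kernels have a common majorant of bounded mass. The corresponding sets $Q_{T'}$ overlap $O(Dr^{7/2})$ times, by the count preceding \eqref{P2}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{count}]
We have $\int_{|f|>\tau}|f|^2\lesssim Z\tau^{-2}$. Since $|P_{T,0}f(x_T)|>\beta$, band-limitedness gives $\beta^2|T|\lesssim\int w_{T,0}|P_{T,0}f|^2$. Lemma \ref{bessel} with $j=0$ and $\tau=c\beta$, for a small $c$, now gives $\sum|T|\lesssim Z\beta^{-4}$. With $\tau=\beta$ it gives
$$\sum_T|T|\int w_j|P_jv_T|^2\lesssim2^{j/10}Z\beta^{-4}.$$

We claim that the same sum with $D_iP_jv_T$ in place of $P_jv_T$ is $O(4^j\rho Z\beta^{-4})$. For $D_1$ this holds because $D_1f$ is the convolution of $f$ with a kernel of mass $O(\rho)$.

On the spectrum of $f$, the operator $D_2$ in the coordinates of $T$ equals $(\delta/s_T)^2m(D)$. Here $m$ is a smooth cutoff of $\lambda\mu/\delta^2$ to $|\mu|\lesssim\delta^2$, independent of $T$. Splitting into sectors of aperture $\delta$ shows that $P_{T,j}m(D)$ has norm $O(2^js_T/\delta)$ on $L^\infty$. Use this bound on $f1_{|f|\le\beta}$, and apply Lemma \ref{bessel} to $m(D)(f1_{|f|>\beta})$. Since $(\delta/s_T)^2\le\rho$, the claim follows.

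Chebyshev's inequality and a sum over $j$ finish the proof.
\end{proof}

\section{The proof of Lemma \ref{energy}}\label{secenergy}

In this section all planks are $\Lambda$-regular. Fix $g$ and $M$ as in (A). Constants may depend on $\Lambda,g,M$. In the coordinates of $T$, define
$$\varphi_T=\beta\big(\gamma\alpha\phi+\eta_T|\alpha|^2g\big),\qquad p_T=\omega(y,z)\int\re(\varphi_T\bar f)\,dy\,dz ,$$
where the $\eta_T$ are complex numbers with $|\eta_T|\le\eta_0$. The directions of $\varphi_T$ lie in $[-M,M]$ and its defects are at most $M^2$ in size. Regularity gives $|\int g\bar v_T\,dy\,dz|\lesssim\gamma(t)$. So, for small $\eta_0$,
\begin{equation}\label{phi}
p_T\sim\beta^2\gamma\omega|\alpha|^2,\qquad|\varphi_T|\lesssim\beta|\alpha|d_{T,0}^{-100}\lesssim\min\big(\beta d_{T,0}^{-96},\ p_T^{1/2}d_{T,0}^{-30}\big).
\end{equation}
The bounds on $\varphi_T$ also hold for $P_{a,s}\varphi_T$ when $s\ge s_T$, because $P_{a,s}$ acts at fixed $t$. Put $h=\sum\varphi_T$. By \eqref{orth}, $\|h\|_2^2\lesssim Z\beta^{-2}$.

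\subsection*{Step 1: Subtracting the wave packets}
Let $0<\eps\le1$. Start with $F=f$ and $\cE=\cE_0$, and go through the planks in order. At the plank $T$, form $F^\circ,F^\pm,b$ as in Lemma \ref{cubic}, in the coordinates of $T$, from $\varphi=\varphi_T$ and the current $F$. The hypotheses of that lemma hold because the scales are nondecreasing. Put
$$n_T=2\eps\re\big(\varphi_T\overline{F^\circ}\big)-\eps^2|\varphi_T|^2 ,$$
and then replace $F$ by $F-\eps\varphi_T$ and $\cE$ by $\cE-\eps b$.

At every stage $\cE$ consists of positive proper pairs, it is orthogonal to $G$, and
\begin{equation}\label{dens}
G+2\re\cE=|F|^2+\sum n_T ,
\end{equation}
where the sum is over the planks treated so far. This identity holds pair by pair. So it persists if we restrict to positive pairs, or apply one multiplier to both factors of every product.

By regularity, \eqref{phi} and \eqref{P1}, the function $F$ used at the plank $T$ satisfies
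\begin{equation}\label{local}
|P_{T,j}F|\le C_j\beta\,d_{T,0}^4 .
\end{equation}

\subsection*{Step 2: The change in energy}
Let $H=4\|\cE\|_2^2-\|F\|_4^4$. Initially $H=\|A\|_2^2-X\le0$. At the plank $T$ it changes by
\begin{multline*}
-8\eps\re\int\bar\cE b+4\eps\re\int\bar\varphi|F|^2F+4\eps^2\Big(\|b\|_2^2-\int|\varphi|^2|F|^2\Big)\\
-2\eps^2\re\int\bar\varphi^2F^2+4\eps^3\re\int|\varphi|^2\bar\varphi F-\eps^4\int|\varphi|^4 .
\end{multline*}
We claim that this is $O(\beta^4|T|)$. Call a quartic integral \emph{local} if it has a factor $\varphi$ and all copies of $F$ may be restricted to directions within $O(s_T)$ of $a_T$. Local integrals are $O(\beta^4|T|)$ by \eqref{phi} and \eqref{local}.

The last three terms are local. For $\int\bar\varphi^2F^2$ this is seen from the third frequency coordinate, in the coordinates of $T$. By Lemma \ref{pairs}, $\|b\|_2^2=\int|\varphi|^2(|F^+|^2+|F^-|^2)$. By \eqref{disc}, only pairs of length $O(Ms_T)$ interact with $|\varphi|^2$, and $F^+\overline{F^-}$ does not. So the third term is local. If $\cE$ is replaced by $[F,F]$, then Lemma \ref{cubic} shows that the first two terms add up to the local integral $4\eps\re\int\bar\varphi(F^\circ)^2\bar F$.

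It remains to estimate $\int(\cE-[F,F])\bar b$. By \eqref{dens}, $\cE-[F,F]$ is the positive part of $\sum_{T'\prec T}n_{T'}-G$. Only pairs of length at least $KMs_T/2$ interact with $b$. These occur only in $[\varphi_{T'},F^\circ]$ and $[F^\circ,\varphi_{T'}]$, with $F^\circ$ taken at the step $T'$, and only when $s_{T'}\ge s_T/6$. On such pairs, positivity can be imposed by a smooth angular cutoff of $F^\circ$ at scale $s_{T'}$. By Lemma \ref{pairs}, we may then assume $|a_{T'}-a_T|\lesssim s_T$ and restrict $F^\pm$ in $b$ to directions within $O(s_T)$ of $a_T$. The total is
$$\lesssim\beta^4\sum_{T'\text{ below }T}\int d_{T,0}^{-92}d_{T',0}^{-92}\lesssim\beta^4|T|$$
by \eqref{P1}. This proves the claim.

From now on $F=f-\eps h$ and $\cE$ denote the final functions. Summing over $T$,
\begin{equation}\label{flat}
\|G+2\re\cE\|_2^2+\|2\im\cE\|_2^2-\|F\|_4^4=X+H\le C(X+Z).
\end{equation}

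\subsection*{Step 3: A correction of mean zero}
The functions $n_T$ change sign, so we correct them. In the coordinates of $T$, let
$$\psi_T=2\eps\big(p_T-\re(\varphi_T\overline{f^\circ})\big),\qquad f^\circ=P_{0,KM}f .$$
This function is real, has bounded spectrum, and satisfies $|\psi_T|\lesssim\beta^2d_0^{-40}$. Also $\int\psi_T\,dy\,dz=0$ for every $t$.

Decompose $\psi_T$ by a smooth even partition of unity $\kappa(4^j\zeta_1,2^j\zeta_2)$, $j\ge0$, where $\kappa$ has compact support away from the origin. Write $\kappa=\kappa^0+\kappa^++\kappa^+(-\,\cdot)$. Here $\kappa^0$ is even and supported away from $\zeta_1=0$, while $\kappa^+$ is supported where $\zeta_2<0$ and $|\zeta_1|$ is very small. This gives $\psi_T=\sum_j(\psi^0_{T,j}+2\re\psi^+_{T,j})$. Because $\psi_T$ has mean zero at each time,
\begin{equation}\label{psij}
|\psi^0_{T,j}|+|\psi^+_{T,j}|\lesssim2^{-j}\beta^2\,8^{-j}d_{T,j}^{-8}.
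\end{equation}

Note that $q_\zeta(2^jc)=\zeta_3-2c(2^j\zeta_2)+c^2(4^j\zeta_1)$. Choose a large constant $m^+$, then the support of $\kappa^+$, and then a large constant $m^0\ge m^+$. We can arrange that $|\Delta|^{1/2}\le2^{m^+-2}$ on all the spectra, and that:
\begin{itemize}
\item on the spectrum of $\psi^+_{T,j}$, $q_\zeta$ has an upcrossing in $|c|\le2^{j+m^+-1}$ and no downcrossing in $|c|\le2^{j+m^++2}$;
\item on the spectrum of $\psi^0_{T,j}$, the vertex and all real roots of $q_\zeta$ lie in $|c|\le2^{j+m^0-1}$.
\end{itemize}
Put $\Psi^*=\sum_{T,j}\psi^*_{T,j}$ for $*=0,+$, and $\Psi=\sum\psi_T=\Psi^0+2\re\Psi^+$. The upcrossing and the vertex are determined by $\zeta$, so \eqref{orth} applies for each $j$. With \eqref{psij} it gives
\begin{equation}\label{Psi}
\|\Psi^0\|_2+\|\Psi^+\|_2\lesssim Z^{1/2}.
\end{equation}

We next show that
\begin{equation}\label{cross}
\Big|\int\Psi^0\re\cE\Big|+\Big|\int\Psi^+\bar\cE\Big|\lesssim X+Z .
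\end{equation}
Fix $T,j,*$, and put $j'=j+m^*$ and $P=P_{T,j'}$. Obtain $\cE'$ by stopping the construction of $\cE$ after the planks of scale at most $2^{j'}s_T$, and applying $P$ to both factors of every product. By Lemma \ref{pairs}, the pairs that this removes or alters do not contribute to $\int\psi^0_{T,j}\re\cE$ or to $\int\psi^+_{T,j}\bar\cE$. In the case $*=+$ we also have $\int\psi^+_{T,j}\cE'=0$, since there is no nearby downcrossing. So in both cases the integral is
$$\lesssim2^{-j}\beta^2\int w_{T,j'}|\re\cE'| .$$

The omitted planks contribute $O(\beta)$ to $Ph$, by \eqref{phi} and \eqref{P2} with $j=0$. Hence \eqref{dens}, \eqref{phi} and \eqref{local} give
$$|\re\cE'|\lesssim|Pf|^2+|Ph|^2+\beta^2+\sum_\theta|Pf_\theta|^2+\beta^2\sum_{T':\,|a_{T'}-a_T|\lesssim2^js_T}d_{T',0}^{-90}.$$
Multiply by $w_{T,j'}$, integrate, and sum over $T$. Apply Lemma \ref{bessel} with $\tau=\beta$ to $f$, to $h$ and to the vector $(f_\theta)$. For the last term, sum in $T$ first, using \eqref{P2}. The result is $O(2^{j/10}(X+Z)\beta^{-2})$. Summing in $j$ proves \eqref{cross}.

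\subsection*{Step 4: Positivity}
Let $N=\sum_T(n_T+\psi_T)$, so that $G+2\re\cE+\Psi=|F|^2+N$. Then
$$N=2\eps\sum_Tp_T-\eps^2\sum_T|\varphi_T|^2-2\eps^2\re\sum_{T'\prec T}\varphi_T\overline{P_{a_T,KMs_T}\varphi_{T'}} .$$
In the last sum only planks $T'$ below $T$ (with $j=0$) occur. By \eqref{phi}, each term is $O((p_T+p_{T'})d_{T,0}^{-30}d_{T',0}^{-30})$. The sum of $d_{T,0}^{-30}d_{T',0}^{-30}$ over $T'$ is bounded by \eqref{P1}, and its sum over $T$ is bounded by \eqref{P2}. Hence there is $\eps_0>0$ such that $N\ge\eps\sum p_T\ge0$ for $\eps\le\eps_0$.

Expanding the squares, we find that
$$\||F|^2+N\|_2^2+\|2\im(\cE+\Psi^+)\|_2^2-\|F\|_4^4$$
equals the left side of \eqref{flat} plus
$$2\int\Psi G+4\int\Psi^0\re\cE+8\re\int\Psi^+\bar\cE+\|\Psi\|_2^2+4\|\im\Psi^+\|_2^2 .$$
These extra terms are $O(X+Z)$ by \eqref{Psi} and \eqref{cross}. Since $N\ge0$, we conclude that
\begin{equation}\label{key}
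\eps\sum_T\int p_T|f-\eps h|^2+\|\im\cE\|_2^2\lesssim X+Z\qquad(0<\eps\le\eps_0).
\end{equation}

\subsection*{Step 5: Conclusion}
Take $\eta_T=0$ and $M=2$, so that the constants depend only on $\Lambda$. Since $f=2(f-\frac{\eps_0}2h)-(f-\eps_0h)$, \eqref{key} gives $\sum\int p_T|f|^2\lesssim X+Z$. This is the first assertion of the lemma.

Now consider a functional of type (A). The function $2\im\cE$ is a quadratic polynomial in $\eps$ with constant term $A$. Its linear coefficient is $-\sum B_T$, where $B_T=2\im b$ and $b$ is formed from $\varphi_T$ and $f$. Evaluating at $\eps=0,\eps_0/2,\eps_0$ gives $\|\sum B_T\|_2^2\lesssim X+Z$. By Lemma \ref{cubic},
$$\int AB_T=4\re\int\overline{[f,f]}\,b-2\re\int|f|^2b=2\re\int\bar\varphi_T\,f^\circ(f-f^\circ)\bar f .$$
Subtract the case $\eta_T=0$, with the same $M$, and use Lemma \ref{area}. This gives
$$\beta^4\sum_T|T|\re\big(\bar\eta_T\cL(v_T)\big)\lesssim X^{1/2}(X+Z)^{1/2}.$$
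Choosing the arguments of the $\eta_T$ proves the required bound.

Finally consider a functional of type (B), and let $g_T=|\alpha|^2g$ in the coordinates of $T$. For small $\rho$, the conditions in (B) hold on the spectrum of $g_T$, and $\Delta>5\rho$ there. As in Step 3, Lemma \ref{pairs} gives
$$\int g_T\bar\cE_0=\int g_T|P_{T,j}f|^2,\qquad\int g_T(\cE_0+\bar\cE_0)=\int g_T|f|^2 .$$
Hence $\beta^2|T|\cL(v_T)=i\int g_TA$. Multiply by unimodular constants, sum over $T$, and use \eqref{orth} and Lemma \ref{area}. This completes the proof of Lemma \ref{energy}. \qed

\section{The proof of Lemma \ref{rigid}}

Suppose that the lemma fails, and let $v_n$ be a counterexample for each $n$. We pass to subsequences without comment.

\subsection*{Step 1: The limit}
By \eqref{reg}, each $P_jv_n$ converges locally uniformly, with uniform polynomial bounds, to a function $u_j$ satisfying $D_1u_j=D_2u_j=0$. Hence $\alpha_n$ converges locally uniformly to $\int u_1\bar\phi\,dy\,dz$. This limit is independent of $t$, since both waves have defect $0$. By \eqref{first} its modulus is at least $1$.

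The bound $I(v_n)\le C_0$ now shows that $v_n$ is bounded in $L^2(\omega)$ on every bounded time interval. So $v_n\rightharpoonup u$ in $L^2_{\rm loc}$, and $|v_n|^2$ converges weakly to a measure $\nu$ with $\int\gamma\omega\,d\nu\le C_0$. The measure $m=\nu-|u|^2\ge0$ is the weak limit of $|v_n-u|^2$.

We have $P_ju=u_j$, and $u_j\to u$ in $L^2$ with a polynomial weight. Thus $u=e^{iy}U(z,t)$, where $U\neq0$ has spectrum on the parabola $\xi_3=\xi_2^2$. The spectra of $\nu$ and $m$ lie in $\{\zeta_1=0\}$. All the functionals $\cL_k$ pass to the limit: their weights are Schwartz and contain the factor $|\alpha_n|^2$, so $I(v_n)\le C_0$ controls the tails. Their limits are zero.

\subsection*{Step 2: The measure $m$ is singular}
Let $g_1,g_2$ be as in (A), and let $\bar m=\int g_1(y)\,dm$, a measure in $(z,t)$. Put $U_M=\chi(D_z/KM)U$. The functionals (A) give
\begin{equation}\label{lim}
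\int\overline{g_2\big(M(z-z_0),M^2(t-t_0)\big)}\;U_M\,\Big[d\bar m+\Big(\int g_1\Big)(U-U_M)\bar U\,dz\,dt\Big]=0 .
\end{equation}
By continuity this holds for all $(z_0,t_0)$.

Since the spectrum of $U$ lies on the parabola, $U_M$ is the convolution of $U$ with $M^3k(Mz,M^2t)$, for a Schwartz function $k$ of integral $1$. Apply the Lebesgue differentiation theorem for parabolic balls. For almost every $(z_0,t_0)$, the parabolic rescalings of $U$ about that point converge to $U(z_0,t_0)$ in $L^2$ with a polynomial weight. The rescalings of $\bar m$ converge, in weighted total variation, to the density $\bar m_{\rm ac}(z_0,t_0)$. Multiplying \eqref{lim} by $M^3$ and letting $M\to\infty$ gives $U\bar m_{\rm ac}=0$ almost everywhere.

We claim that $U\ne0$ almost everywhere. Its spectrum lies in $\xi_3\ge0$. So, for large $l$ and almost every $z$, the function $(t+i)^{-l}U(z,t)$ belongs to the Hardy space $H^2$ in $t$. Such a function vanishes either identically or on a null set. Suppose it vanished identically for a set of $z$ of positive measure. Convolving $U$ in $t$ with any band-limited Schwartz function would give a band-limited, hence real analytic, function vanishing on a set of positive measure. This would force $U=0$.

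Thus $\bar m$ is singular. Since $g_1>0$, the measure $m$ is concentrated on $\RR\times\mathcal N$ for a null set $\mathcal N\subset\RR^2$. For compact sets $C$ disjoint from $\RR\times\mathcal N$ we have $\int_C|v_n-u|^2\to0$. Hence $v_n\to u$ locally in measure.

\subsection*{Step 3: The limit is a plane wave}
The functionals (B) give $\int g\,(d\nu-2|u_j|^2)=0$. A pair on the parabola contributes the frequency $(a-a',a^2-a'^2)$. If this lies in the spectrum of $g_2$, then $|a|,|a'|<2^j$ by the choice of $j$. So $\int g|u_j|^2=\int g|u|^2$, and therefore $\int g\,dm=\int g_2|U|^2$.

Because the spectrum of $m$ lies in $\{\zeta_1=0\}$, the signed measure $m_0=\int g_1(y)\,dm$ is the same for all the functions $g_1$ in (B). It is singular, by Step 2. We have shown that the real tempered measure $m_0-|U|^2$ has spectrum in $\{\zeta_2=0\}$. It is therefore a polynomial in $z$ whose coefficients are measures in $t$. Taking absolutely continuous parts, we see that $|U|^2$ also has spectrum in $\{\zeta_2=0\}$.

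Let $\phi_1,\phi_2$ be real bumps with disjoint compact supports, and put $U_{(i)}=\phi_i(D_z)U$. The product $U_{(1)}\overline{U_{(2)}}$ is obtained from $|U|^2$ by the smooth multiplier $\phi_1(a)\phi_2(a')$, where $a,a'=\frac12(\zeta_3/\zeta_2\pm\zeta_2)$. This multiplier is supported away from $\zeta_2=0$, so the product vanishes. Both factors are real analytic, so one of them is zero. It follows that the spectrum of $U$ is a single point $(a,a^2)$, and $U$ is a polynomial times $e^{i(az+a^2t)}$.

By \eqref{reg} and Fatou's lemma, $\int(1+|x|)^{-4}|u|^2<\infty$, so the polynomial is constant. Finally, \eqref{first} gives $|u|=|P_{a,1/2}u(0)|\le1$. Since $v_n\to u$ locally in measure, $|\{|x|\le r:|v_n|>2\}|\to0$. This contradicts the choice of $v_n$. Lemma \ref{rigid} follows, and with it Theorem \ref{main}. \qed

\end{document}
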